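\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newtheorem{question}[equation]{Question}
\newtheorem{notation}[equation]{Notation}

\theoremstyle{plain}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}

\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
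\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\Sim}{\mathrm{Sim}}
\newcommand{\Cell}{\mathrm{Cell}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\cofib}{cofib}

\title{Finiteness Obstructions in Arbitrary $\infty$-Categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Wall's finiteness theorem in every compactly generated $\infty$-category, without connectivity hypotheses: a compact object can be built from the generators by finite colimits if and only if its cotangent complex vanishes in reduced $K_0$. In particular, this decides which compact $\E_\infty$-rings, connective or not, are finite cell algebras. We deduce the theorem from a classification of the dense subcategories of any $\infty$-category with finite colimits, extending Thomason's classification in the stable case. We also show that Whitehead torsion classifies finite cell structures in the same generality.
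\end{abstract}

\tableofcontents

\section{Introduction}

Spaces, structured ring spectra and most other objects of homotopy theory come with two notions of finite presentation. We use commutative dg algebras over $\mathbb{Q}$, unbounded in both directions, as a running example. Let $\A$ be a presentable $\infty$-category, generated under colimits by a set $\G$ of compact objects; in the example, $\G$ consists of the free algebras on a single cycle. An object is \emph{finite} if it lies in the closure of $\G$ under finite colimits. For an algebra this means that it is quasi-isomorphic to some $\mathbb{Q}[x_1,\dots,x_r]$ in which each $dx_j$ is a polynomial in $x_1,\dots,x_{j-1}$. An object is \emph{compact} if it is a retract of a finite one. Compactness can be read off from the functor that an object corepresents, but only finiteness provides a presentation.

\begin{question}\label{q:main}
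When is a compact object finite, and in how many ways?
\end{question}

For spaces, the two halves of this question were answered by Wall \cite{Wall} and Whitehead \cite{Whitehead}. Wall's argument has three steps.
\begin{enumerate}
\item Attach cells in increasing dimensions to find a highly connected map $F\to X$ with $F$ finite.
\item Show that the relative chains form a shifted finitely generated projective module over $\Z[\pi_1X]$.
\item If that module is stably free, use the Hurewicz theorem to kill it with finitely many cells.
\end{enumerate}
Each step depends on connectivity. In our example there is no lowest dimension to start from, and a new generator can change the homology in all degrees. There is also no Hurewicz theorem: the derived ring of functions on the punctured plane has vanishing cotangent complex over $\mathbb{Q}[x,y]$, although it differs from $\mathbb{Q}[x,y]$. We show that the answer to Question \ref{q:main} nevertheless always takes the classical form.

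\subsection{Finiteness}

Every object $X$ of $\A$ has a cotangent complex $L_X$ in the stabilisation $\Sp(\A_{/X})$, and $L_X$ is compact if $X$ is. Let $\widetilde{\K}(X)$ be the quotient of $K_0(\Sp(\A_{/X})^\omega)$ by the classes of the objects $g_*L_G$, for all maps $g:G\to X$ with $G\in\G$.

\begin{theorem}[Theorem \ref{thm:wall}]\label{intro:wall}
A compact object $X$ of $\A$ is finite if and only if $[L_X]=0$ in $\widetilde{\K}(X)$.
\end{theorem}

For instance, a compact $\E_\infty$-algebra $A$ over any $\E_\infty$-ring is a finite cell algebra exactly when $[L_A]$ is a multiple of $[A]$ in $K_0(A)$. Corollary \ref{cor:algebras} treats $\E_n$-algebras for all $n$.

Theorem \ref{intro:wall} is a consequence of a statement that involves no generators. Let $\C$ be a small $\infty$-category with finite colimits. A full subcategory is \emph{dense} if it is closed under finite colimits and every object of $\C$ is a retract of one of its objects. The groups
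$$\K(X)=K_0(\C_{X//X})$$
form a functor from $\C$ to abelian groups, and $X\sqcup X$ defines a class $\chi(X)\in\K(X)$.

\begin{theorem}[Theorem \ref{thm:dense}]\label{intro:dense}
Sending $H$ to $\{X\in\C : \chi(X)\in H(X)\}$ is a bijection from the subfunctors of $\K$ to the dense subcategories of $\C$.
\end{theorem}

The proof approaches $X$ through the objects $X\otimes S^n$, which take the place of skeleta. For odd $n$, the object $X\otimes S^n$ belongs to every dense subcategory. It is also the $n$-fold suspension of $X\sqcup X$ relative to $X$. For large $n$, it is therefore a stable question whether $X$ can be obtained from $X\otimes S^n$ by attaching finitely many cells.

\subsection{Other finiteness obstructions}

For stable $\C$, Theorem \ref{intro:dense} is due to Thomason \cite{Thomason}, and we use his result in the proof. Wall's theorem has been extended to equivariant spaces; see L\"uck \cite{Lueck}, who also characterises the obstruction as a universal additive invariant. Baues \cite{Baues} proves the theorems of Wall and Whitehead for cofibration categories with a Blakers--Massey property; see \cite{BauesFerrario} for an application to fibred spaces. For connective $\E_\infty$-rings, the criterion can be extracted from the proof of \cite[Theorem 7.4.3.18]{HA}. All of these unstable results use induction on connectivity.

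The closest earlier result is Efimov's finiteness theorem for dg categories \cite{Efimov}. It needs no connectivity, and its obstruction is the class of the diagonal bimodule. We recall Efimov announcing analogues for other algebraic structures. We know of no published proof for nonconnective commutative dg algebras or $\E_\infty$-rings, or of a general statement such as Theorem \ref{intro:dense}.

The finiteness of $X\otimes S^1$ is Mather's trick \cite{Mather}. For spaces, the finiteness of $X\times S^{2n+1}$ is usually deduced from Wall's theorem and Gersten's product formula \cite{Gersten}; we reverse this implication. The $K$-theory of retractive objects goes back to Waldhausen \cite{Waldhausen}. It is studied for general $\infty$-categories, in dual form, by Dauser and Kuijper \cite[Section 4]{DK}, and our Lemma \ref{lem:tangent} follows their computation for $\E_\infty$-rings.

\subsection{Relation to simple homotopy theory}

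The second half of Question \ref{q:main} concerns uniqueness. Once a class of cells has been fixed, we identify two finite cell structures if they differ by reordering cells and by inserting cancelling pairs. The resulting classes form a torsor under an abelian group $\Wh(X)$. Groups of this kind were defined geometrically by Eckmann--Maumary \cite{EM} and Siebenmann \cite{Siebenmann}; see \cite{KP} for an abstract treatment. Their classical computation proceeds by trading cells, which again requires connectivity.

\begin{theorem}[Theorem \ref{thm:whitehead}]\label{intro:whitehead}
Let $X$ be an object of a small $\infty$-category with finite colimits and a class of cells. Then $\Wh(X)$ is the fundamental group of the cofibre of an assembly map, whose target is the $K$-theory of the finite retractive objects over $X$.
\end{theorem}

For spaces this is the familiar description of the Whitehead group through assembly \cite{Waldhausen}; see \cite{Harr} for a recent categorical version. For a non-zero finite algebra $A$ in our running example, it gives $\Wh(A)=K_1(A)/\mathbb{Q}^\times$.

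\subsection{Notation}

Throughout, $\C$ is a small $\infty$-category with finite colimits and initial object $\emptyset$. Subcategories are closed under equivalences. We write $X\otimes T$ for the colimit of the constant diagram on a finite space $T$ with value $X$, and $\nabla_f:Z\sqcup_YZ\to Z$ for the codiagonal of $f:Y\to Z$.

\begin{notation}
Let $\R(X)=\C_{X//X}$ be the $\infty$-category of \emph{retractive objects} over $X$: diagrams $X\xrightarrow{s}Y\xrightarrow{r}X$ with a homotopy $rs\simeq\id_X$. We call $s$ the section and $r$ the retraction. The object $X$ is a zero object of $\R(X)$, and pushouts are computed in $\C$. A map $g:X\to X'$ induces a functor $g_*=X'\sqcup_X(-):\R(X)\to\R(X')$ that preserves finite colimits.
\end{notation}

\begin{notation}
Let $\R$ be a small pointed $\infty$-category with finite colimits. The group $K_0(\R)$ is generated by the equivalence classes of objects, with a relation $[Y]=[Y']+[Y/Y']$ for every morphism $Y'\to Y$. Since $[\Sigma Y]=-[Y]$, every element is the class of an object. We write $\SW(\R)$ for the colimit of
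$$\R\xrightarrow{\Sigma}\R\xrightarrow{\Sigma}\cdots.$$
This $\infty$-category is stable, and $\mathrm{Ind}(\SW(\R))\simeq\Sp(\mathrm{Ind}(\R))$ \cite[Section C.1.1]{SAG}. The map $K(\R)\to K(\SW(\R))$ of connective $K$-theory spectra is an equivalence, because $K$-theory preserves filtered colimits and $\Sigma$ acts by $-1$.
\end{notation}

\section{Finite morphisms and Euler classes}

We begin with the closure properties of finite cell attachments.

\begin{definition}
A \emph{class of cells} is a class $\I$ of morphisms of $\C$ that is closed under equivalence and under passage to codiagonals. A morphism is \emph{$\I$-finite} if it is an equivalence or a finite composite of cobase changes of cells. We write $\R_\I(X)\subseteq\R(X)$ for the full subcategory of objects whose section is $\I$-finite.
\end{definition}

The maps $S^{n-1}\to *$ for $n\geq0$ form a class of cells in spaces. Another example is the class of all morphisms of a full subcategory closed under finite colimits.

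\begin{lemma}\label{lem:finite}
Let $f:Y\to Z$ be $\I$-finite.
\begin{itemize}
\item[(1)] The codiagonal $\nabla_f$ is $\I$-finite.
\item[(2)] Every retraction $r:Z\to Y$ of $f$ is $\I$-finite.
\item[(3)] If $g:Z\to Z'$ is such that $gf$ is $\I$-finite, then $g$ is $\I$-finite.
\end{itemize}
In particular, every morphism in $\R_\I(X)$ is $\I$-finite, and $\R_\I(X)$ is closed under finite colimits in $\R(X)$.
\end{lemma}

\begin{proof}
The codiagonal of a cobase change of $i$ is a cobase change of $\nabla_i$. For a composite $Y\to U\to Z$, the codiagonal factors as
$$Z\sqcup_YZ\to Z\sqcup_UZ\to Z,$$
where the first map is a cobase change of $U\sqcup_YU\to U$. This proves (1) by induction on the number of cells.

The cobase change of $Z\to Z\sqcup_YZ\to Z$ along $r$ is $Y\xrightarrow{f}Z\xrightarrow{r}Y$. So $r$ is a cobase change of $\nabla_f$, which gives (2).

For (3), factor $g$ as $Z\to Z\sqcup_YZ'\to Z'$. The first map is a cobase change of $gf$. The second is a retraction of $Z'\to Z\sqcup_YZ'$, which is a cobase change of $f$. The final assertions follow from (3).
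\end{proof}

\begin{lemma}\label{lem:odd}
Let $\D\subseteq\C$ be dense. Then $X\otimes S^n$ lies in $\D$ for every $X\in\C$ and every odd $n\geq1$.
\end{lemma}

\begin{proof}
Choose $i:X\to F$ and $p:F\to X$ with $F\in\D$ and $pi\simeq\id_X$. Let $M$ be the pushout of
$$F\xleftarrow{(i,\id)}X\sqcup F\xrightarrow{(\id,p)}X.$$
The left map is the cobase change of the fold map $X\sqcup X\to X$ along $\id\sqcup i$. Hence $M$ is the coequaliser of $\id_X$ and $pi$, which is $X\otimes S^1$. By symmetry, $M$ is also the coequaliser of $\id_F$ and $ip$, so it lies in $\D$. This settles $n=1$ for all $X$.

The sphere $S^{n+2}$ is the join of $S^n$ and $S^1$. Therefore $X\otimes S^{n+2}$ is the pushout of
$$X\otimes S^n\leftarrow (X\otimes S^n)\otimes S^1\to X\otimes S^1.$$
The last two objects lie in $\D$ by the case $n=1$, and we conclude by induction.
\end{proof}

\begin{definition}
Let $\K$ be the functor from the homotopy category of $\C$ to abelian groups given by $\K(X)=K_0(\R(X))$. The \emph{Euler class} of a morphism $f:Y\to X$ is
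$$\chi(f)=[X\sqcup_YX]\in\K(X),$$
where the section is the first inclusion and the retraction is $\nabla_f$. We put $\chi(X)=\chi(\emptyset\to X)$.
\end{definition}

Equivalences have Euler class zero. For $g:F\to X$ we have $g_*\chi(F)=[X\sqcup F]$.

\begin{lemma}\label{lem:euler}
Euler classes have the following properties.
\begin{itemize}
\item[(1)] For $Y\xrightarrow{f}X\xrightarrow{g}Z$ we have $\chi(gf)=g_*\chi(f)+\chi(g)$.
\item[(2)] Let $f':Y'\to X'$ be a cobase change of $f:Y\to X$, and let $h:X\to X'$ be the induced map. Then $\chi(f')=h_*\chi(f)$. Consequently
$$\chi(X')=\chi(X)+\chi(Y')-\chi(Y),$$
where all terms are pushed forward to $\K(X')$.
\item[(3)] For $Y\in\R(X)$ with retraction $r$ we have $\chi(r)=-[Y]$.
\item[(4)] For every $X$ we have $\chi(X\otimes S^1)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (1) is the relation given by the cofibre sequence
$$Z\sqcup_YX\to Z\sqcup_YZ\to Z\sqcup_XZ$$
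in $\R(Z)$. For (2), both $X'\sqcup_{Y'}X'$ and $h_*(X\sqcup_YX)$ are equivalent to $X'\sqcup_YX$; the sum formula then follows from (1). Part (3) holds because $X\sqcup_YX$ is the suspension of $Y$ in $\R(X)$.

For (4), apply the sum formula to $X\sqcup X$ and then to $X\otimes S^1=X\sqcup_{X\sqcup X}X$. This writes $\chi(X\otimes S^1)$ as a sum of four images of $\chi(X)$, two with each sign. The four maps $X\to X\otimes S^1$ are induced by points of $S^1$, so they are homotopic.
\end{proof}

\begin{lemma}\label{lem:realise}
For every $Z\in\C$ and $a\in\K(Z)$, there is an object $Z'\in\R(Z)$, with section $s$, such that $\chi(Z')=s_*(\chi(Z)+a)$.
\end{lemma}

\begin{proof}
Choose $Y\in\R(Z)$ with $[Y]=-a$. Its retraction $r$ has $\chi(r)=a$. Put $Z'=Z\sqcup_YZ$, with inclusions $s,s':Z\to Z'$. These are homotopic, since $sr\simeq s'r$ and $r$ has a section. As $s$ is a cobase change of $r$, we get $\chi(s)=s'_*a=s_*a$. Now apply Lemma \ref{lem:euler}(1).
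\end{proof}

\section{Dense subcategories}

We use the stable case in the following form.

\begin{theorem}[{\cite[Theorem 2.1, Corollary 2.3]{Thomason}}]\label{thm:thomason}
Let $\mathcal{T}$ be a small stable $\infty$-category, and let $\mathcal{T}'$ be a full stable subcategory such that every object of $\mathcal{T}$ is a retract of an object of $\mathcal{T}'$. Then $K_0(\mathcal{T}')\to K_0(\mathcal{T})$ is injective, and an object of $\mathcal{T}$ lies in $\mathcal{T}'$ if and only if its class lies in the image.
\end{theorem}

For a dense subcategory $\D$, we take the morphisms of $\D$ as cells, and speak of $\D$-finite morphisms and of $\R_\D(X)$.

\begin{lemma}\label{lem:SWdense}
If $\D\subseteq\C$ is dense, then every object of $\SW(\R(X))$ is a retract of an object of the full stable subcategory $\SW(\R_\D(X))$.
\end{lemma}

\begin{proof}
The retracts of objects of $\SW(\R_\D(X))$ form a stable subcategory, so it suffices to show that it contains each $Y\in\R(X)$. Given any map $Z\to X$, write $Z$ as a retract of some $F\in\D$, and map $F$ to $X$ through $Z$. Then $X\sqcup Z$ is a retract in $\R(X)$ of $X\sqcup F\in\R_\D(X)$. Finally, $Y$ is the cofibre of $\id\sqcup s:X\sqcup X\to X\sqcup Y$.
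\end{proof}

\begin{theorem}\label{thm:dense}
For a subfunctor $H\subseteq\K$ of abelian groups, let $\D_H\subseteq\C$ be the full subcategory of objects $X$ with $\chi(X)\in H(X)$. For a dense subcategory $\D\subseteq\C$, let $H_\D(X)\subseteq\K(X)$ be the subgroup generated by the classes $g_*\chi(F)$, for all $g:F\to X$ with $F\in\D$. These constructions are mutually inverse, order-preserving bijections between subfunctors of $\K$ and dense subcategories of $\C$.
\end{theorem}

\begin{proof}
Clearly $H_\D$ is a subfunctor, and both constructions preserve inclusions. The subcategory $\D_H$ contains $\emptyset$, and it is closed under pushouts by Lemma \ref{lem:euler}(2). It is dense, since $X$ is a retract of $X\otimes S^1$, which lies in $\D_H$ by Lemma \ref{lem:euler}(4).

We next show that $\D_{H_\D}=\D$. The inclusion $\supseteq$ is immediate. Suppose that $\chi(X)\in H_\D(X)$. Then $[X\sqcup X]$ is an integer combination of classes $[X\sqcup F]$ of objects of $\R_\D(X)$. By Lemma \ref{lem:SWdense} and Theorem \ref{thm:thomason}, the image of $X\sqcup X$ in $\SW(\R(X))$ is equivalent to an object of $\SW(\R_\D(X))$. An equivalence in a filtered colimit of $\infty$-categories exists at a finite stage. Hence
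$$\Sigma^n(X\sqcup X)\simeq X\otimes S^n$$
lies in $\R_\D(X)$ for all sufficiently large $n$, where the suspension is taken in $\R(X)$. Choose such an $n$ that is odd. The section $X\to X\otimes S^n$ is $\D$-finite, so by Lemma \ref{lem:finite}(2) the retraction
$$X\otimes S^n\to X$$
is $\D$-finite as well. Its source lies in $\D$ by Lemma \ref{lem:odd}. Since $\D$ is closed under pushouts, $X$ lies in $\D$.

It remains to show that $H_{\D_H}=H$. The inclusion $\subseteq$ holds because $H$ is a subfunctor. Let $a\in H(X)$. Put $Z=X\otimes S^1$, with maps $j:X\to Z$ and $p:Z\to X$ such that $pj\simeq\id_X$. Since $\chi(Z)=0$, Lemma \ref{lem:realise} provides $F\in\R(Z)$ with $\chi(F)=(sj)_*a$. This class lies in $H(F)$, so $F\in\D_H$. If $r:F\to Z$ is the retraction, then $a=(pr)_*\chi(F)$ lies in $H_{\D_H}(X)$.
\end{proof}

In particular, idempotent completeness can be tested after stabilisation. Here and below we use that a filtered colimit of idempotent complete $\infty$-categories is idempotent complete \cite[Section 4.4.5]{HTT}.

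\begin{corollary}
A small $\infty$-category $\D$ with finite colimits is idempotent complete if and only if $\SW(\D_{F//F})$ is idempotent complete for every $F\in\D$.
\end{corollary}

\begin{proof}
If $\D$ is idempotent complete, then so is $\D_{F//F}$, and hence so is $\SW(\D_{F//F})$. For the converse, regard $\D$ as a dense subcategory of $\C=\mathrm{Ind}(\D)^\omega$. For $F\in\D$ we have $\R_\D(F)=\D_{F//F}$. The hypothesis and Lemma \ref{lem:SWdense} show that $\K(F)$ is generated by the classes of objects $Y\in\D_{F//F}$. By Lemma \ref{lem:euler}, $[Y]=r_*\chi(Y)-\chi(F)$, so $H_\D(F)=\K(F)$. If $X$ is a retract of $F$, then $\K(F)\to\K(X)$ is surjective. Thus $H_\D=\K$, and $\D=\C$.
\end{proof}

\subsection{Comparison to the cotangent complex}

Let $\A$ be a compactly generated $\infty$-category, and take $\C=\A^\omega$. The cotangent complex $L_X\in\Sp(\A_{/X})$ is the suspension spectrum of the retractive object $X\sqcup X$ \cite[Section 7.3.2]{HA}. For $g:G\to X$, its base change $g_*L_G$ is the suspension spectrum of $X\sqcup G$.

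\begin{lemma}\label{lem:tangent}
For compact $X$, there is an equivalence $\SW(\R(X))\simeq\Sp(\A_{/X})^\omega$. The induced isomorphism $\K(X)\cong K_0(\Sp(\A_{/X})^\omega)$ sends $g_*\chi(G)$ to $[g_*L_G]$ for every $g:G\to X$ with $G$ compact.
\end{lemma}

\begin{proof}
Filtered colimits in $\A_{X//X}$ are computed in $\A$, and its mapping spaces are finite limits of mapping spaces of $\A$. So the objects of $\R(X)$ are compact in $\A_{X//X}$. They generate, since the objects $X\sqcup G$ jointly detect equivalences. Therefore $\A_{X//X}\simeq\mathrm{Ind}(\R(X))$, and
$$\Sp(\A_{/X})\simeq\Sp(\A_{X//X})\simeq\mathrm{Ind}(\SW(\R(X))).$$
As $\R(X)$ is idempotent complete, so is $\SW(\R(X))$. It is thus the full subcategory of compact objects. The equivalence is induced by the suspension spectrum functor, which gives the last assertion.
\end{proof}

\begin{theorem}\label{thm:wall}
Let $\G$ be a set of compact objects that generates $\A$ under colimits.
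\begin{itemize}
\item[(1)] A compact object $X$ is finite if and only if $[L_X]=0$ in $\widetilde{\K}(X)$.
\item[(2)] For every finite $F$ and every $a\in\widetilde{\K}(F)$, there is a compact object $X$, retractive over $F$, whose obstruction $[L_X]$ maps to $a$ under the retraction.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\D$ be the subcategory of finite objects. The functor $\mathrm{Ind}(\D)\to\A$ is fully faithful and preserves colimits, and its image contains $\G$. It is therefore an equivalence, so $\D$ is dense in $\A^\omega$.

Let $H(X)\subseteq\K(X)$ be generated by the classes $g_*\chi(G)$ with $G\in\G$. By Lemma \ref{lem:tangent}, $\widetilde{\K}=\K/H$. We have $H\subseteq H_\D$, so $\D_H\subseteq\D$ by Theorem \ref{thm:dense}. On the other hand, $\D_H$ contains $\G$ and is closed under finite colimits. Hence $\D_H=\D$, which is (1). Part (2) follows from Lemma \ref{lem:realise}.
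\end{proof}

\subsection{Structured ring spectra}

Let $k$ be an $\E_\infty$-ring, let $1\leq n\leq\infty$, and let $\A$ be the $\infty$-category of $\E_n$-algebras over $k$. It is generated by the free algebras $P_m$ on the modules $\Sigma^mk$, for $m\in\Z$. The codiagonal of the augmentation $P_m\to k$ is the augmentation $P_{m+1}\to k$, so the augmentations form a class of cells $\I$. A \emph{finite cell algebra} is an algebra $A$ for which $k\to A$ is $\I$-finite.

We write $U_A$ for the enveloping algebra of $A$, whose modules are the operadic $A$-modules. Thus $U_A=A$ for $n=\infty$, and $U_A=A\otimes_kA^{\mathrm{op}}$ for $n=1$.

\begin{corollary}\label{cor:algebras}
A compact $\E_n$-algebra $A$ over $k$ is a finite cell algebra if and only if $[L_A]$ is an integer multiple of $[U_A]$ in $K_0(U_A)$. For $n<\infty$, this holds if and only if $[A]$ is such a multiple.
\end{corollary}

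\begin{proof}
Finite cell algebras are finite, and they include the algebras $P_m=k\sqcup_{P_{m-1}}k$. They are closed under finite colimits by Lemma \ref{lem:finite}(3). So they are exactly the finite objects.

By \cite[Theorem 7.3.4.13]{HA}, the $\infty$-category $\Sp(\A_{/A})$ is that of $U_A$-modules, and $\Omega^\infty M$ is the trivial square-zero extension $A\oplus M$. For $g:P_m\to A$, the space of lifts of $g$ to $A\oplus M$ is $\Map_k(\Sigma^mk,M)$. Hence $g_*L_{P_m}\simeq\Sigma^mU_A$, and the first claim follows from Theorem \ref{thm:wall}. For $n<\infty$ there is a cofibre sequence $U_A\to A\to\Sigma^nL_A$ of $U_A$-modules \cite[Theorem 7.3.5.1]{HA}, which gives the second.
\end{proof}

In particular, every compact algebra with vanishing cotangent complex is a finite cell algebra.

\begin{example}
Let $k$ be a field of characteristic zero, let $V$ be a smooth affine variety over $k$, and let $U\subseteq V$ be a non-empty open subset. The algebra $A=R\Gamma(U,\mathcal{O})$ is nonconnective unless $U$ is affine.

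This algebra is compact. Indeed, $\mathcal{O}(V)$ is compact over $k$, and $A$ is the idempotent $\mathcal{O}(V)$-algebra that kills the Koszul complex $Q$ on equations for $V\setminus U$. The space of $\mathcal{O}(V)$-algebra maps $A\to B$ is contractible if the ring $\mathrm{End}(Q)\otimes_{\mathcal{O}(V)}B$ is zero, and empty otherwise. This functor of $B$ preserves filtered colimits.

Perfect $A$-modules are perfect complexes on $U$, and $L_A$ corresponds to $\Omega^1_U$. So $A$ has a model $k[x_1,\dots,x_r]$ with $dx_j\in k[x_1,\dots,x_{j-1}]$ if and only if
$$[\Omega^1_U]=\dim(U)\cdot[\mathcal{O}_U]\quad\text{in }K_0(U).$$
This holds for every open subset of affine space. It fails whenever the canonical bundle of $U$ is non-trivial.
\end{example}

\subsection{Localisations}

Thomason--Trobaugh \cite{TT} and Neeman \cite{Neeman} show that $K_0$ decides which compact objects lift along a localisation of stable categories. The same is true unstably. Let $S$ be a set of morphisms between compact objects of a compactly generated $\infty$-category $\A$, and let $\lambda:\A\to\mathcal{B}$ be the localisation onto the $S$-local objects. These are closed under filtered colimits, so $\lambda(\A^\omega)$ is a class of compact generators of $\mathcal{B}$.

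\begin{corollary}
A compact object $Y$ of $\mathcal{B}$ is the localisation of a compact object of $\A$ if and only if $[L_Y]$ lies in the subgroup of $K_0(\Sp(\mathcal{B}_{/Y})^\omega)$ generated by the classes $[g_*L_{\lambda X}]$, for $X\in\A^\omega$ and $g:\lambda X\to Y$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:wall}, it suffices to prove that the full subcategory on $\lambda(\A^\omega)$ is closed under pushouts. Let $\overline{S}$ be the class of morphisms of $\A^\omega$ inverted by $\lambda$. For compact $X$, the full subcategory of $(\A^\omega)_{X/}$ on the maps $X\to X'$ in $\overline{S}$ has finite colimits, so it is filtered. Let $X_\infty$ be the colimit of the objects $X'$.

For $P\to Q$ in $\overline{S}$, every map $P\to X_\infty$ factors through some $X'$, and then extends to $Q$ by way of $X'\sqcup_PQ$. As $\overline{S}$ is closed under codiagonals, the map $\Map(Q,X_\infty)\to\Map(P,X_\infty)$ and all its iterated diagonals are surjective on $\pi_0$. This map is therefore an equivalence. So $X_\infty$ is local, and $X_\infty\simeq\lambda X$.

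It follows that for compact $W$, every map $\lambda W\to\lambda X$ comes from a map $W\to X'$ with $X'$ as above. Hence every span in $\lambda(\A^\omega)$ lifts to $\A^\omega$. Since $\lambda$ preserves pushouts, the claim follows.
\end{proof}

\section{Relation to simple homotopy theory}

We return to an arbitrary $\C$ and fix a class of cells $\I$. In this section we count the ways in which a morphism can be $\I$-finite.

\begin{definition}
A \emph{cell structure} on $f:Y\to Z$ consists of a sequence $Y=Y_0\to\dots\to Y_l$ with $l\geq0$, pushout squares exhibiting each step as a cobase change of a cell, and an equivalence $Y_l\simeq Z$ under $Y$. Let $\Sim(f)$ be the set of equivalence classes of cell structures, modulo the following two moves.
\begin{itemize}
\item[(I)] \emph{Interchange.} If $Y_{j-1}\to U$ and $Y_{j-1}\to V$ are attachments of single cells and $Y_{j+1}=U\sqcup_{Y_{j-1}}V$, replace $Y_{j-1}\to U\to Y_{j+1}$ by $Y_{j-1}\to V\to Y_{j+1}$.
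\item[(E)] \emph{Expansion.} Given a cell $i:A\to B$ and a map $B\to Y_j$, insert the two steps $Y_j\to Y_j\sqcup_AB\to Y_j$, which are cobase changes of $i$ and $\nabla_i$.
\end{itemize}
We put $\Wh(Z)=\Sim(\id_Z)$.
\end{definition}

Concatenation gives associative products $\Sim(f)\times\Sim(g)\to\Sim(gf)$, written $u\cdot v$, with the empty structures as units. Cell structures can also be pushed out. We write $g_*u$ for the cobase change of $u$ along $g$; this operation preserves products. For $f:Y\to U$ and $g:Y\to V$, and for $u\in\Sim(f)$ and $v\in\Sim(g)$, repeated use of (I) gives
\begin{equation}\label{eq:interchange}
u\cdot f_*v=v\cdot g_*u\quad\text{in }\Sim(Y\to U\sqcup_YV).
\end{equation}
Taking $f=\id_Y$, we obtain
\begin{equation}\label{eq:slide}
w\cdot v=v\cdot g_*w\quad\text{for }w\in\Wh(Y).
\end{equation}

\begin{lemma}\label{lem:inverse}
For $f:Y\to Z$ and $u\in\Sim(f)$, there is $u^\nabla\in\Sim(\nabla_f)$ with $f_*u\cdot u^\nabla=1$ in $\Wh(Z)$.
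\end{lemma}

\begin{proof}
For no cells this is trivial, and for a single cell it is the move (E). Suppose that the claim holds for $u\in\Sim(f)$ and $v\in\Sim(g)$, where $Y\xrightarrow{f}U\xrightarrow{g}Z$. Consider the pushout square
$$
\begin{array}{ccc}
Z\sqcup_YU & \longrightarrow & Z\sqcup_YZ\\
\downarrow & & \downarrow\\
Z & \longrightarrow & Z\sqcup_UZ.
\end{array}
$$
The top and bottom maps carry cobase changes $v'$ and $g_*v$ of $v$. The left and right maps carry cobase changes $u'$ and $u''$ of $u^\nabla$. By \eqref{eq:interchange}, $v'\cdot u''=u'\cdot g_*v$. Put $(u\cdot v)^\nabla=u''\cdot v^\nabla$. Then
\begin{align*}
(gf)_*(u\cdot v)\cdot(u\cdot v)^\nabla&=(gf)_*u\cdot v'\cdot u''\cdot v^\nabla\\
&=\big((gf)_*u\cdot u'\big)\cdot\big(g_*v\cdot v^\nabla\big)=g_*(f_*u\cdot u^\nabla)=1.\qedhere
\end{align*}
\end{proof}

\begin{proposition}\label{prop:torsor}
The monoid $\Wh(Z)$ is an abelian group. If $f:Y\to Z$ is $\I$-finite, then $\Sim(f)$ is a torsor under $\Wh(Z)$.
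\end{proposition}

\begin{proof}
Commutativity follows from \eqref{eq:slide}, and inverses exist by Lemma \ref{lem:inverse} applied to $\id_Z$.

Let $u,v\in\Sim(f)$. By \eqref{eq:interchange}, $v\cdot f_*u=u\cdot f_*v$ as structures on $Y\to Z\sqcup_YZ$. Here $f_*u$ is a structure on the first inclusion of $Z$, and $f_*v$ on the second. Appending $u^\nabla$ gives $v=u\cdot(f_*v\cdot u^\nabla)$. So the action is transitive.

Suppose that $u\cdot w=u$ with $w\in\Wh(Z)$. Cobase change along $f$ gives $f_*u\cdot j_*w=f_*u$, where $j:Z\to Z\sqcup_YZ$ is the second inclusion. Append $u^\nabla$. Since $j_*w\cdot u^\nabla=u^\nabla\cdot w$ by \eqref{eq:slide}, we find $w=1$. So the action is free.
\end{proof}

We now define the assembly map. A \emph{cell over $X$} is a pair $c=(i,b)$ of a cell $i:A\to B$ and a map $b:B\to X$. These pairs form a space $\Cell(X)$, with a self-map $\sigma(i,b)=(\nabla_i,b)$. Put $E(c)=X\sqcup_AB\in\R_\I(X)$. The retraction $E(c)\to X$ is a cobase change of $\nabla_i$, so there is a cofibre sequence
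\begin{equation}\label{eq:cancel}
E(c)\to X\to E(\sigma c)
\end{equation}
in $\R_\I(X)$, natural in $c$. It provides a null-homotopy of $E+E\sigma$ in $K$-theory.

\begin{definition}
Let $\mathbf{H}(X)$ be the cofibre of $1+\sigma$ on $\Sigma^\infty_+\Cell(X)$. The \emph{assembly map}
$$\alpha:\mathbf{H}(X)\to K(\R_\I(X))$$
is induced by $E$ and this null-homotopy.
\end{definition}

We compute the first two homotopy groups of its cofibre using determinant functors. Let $\R$ be a pointed $\infty$-category with finite colimits and let $\mathcal{P}$ be a Picard groupoid. A \emph{determinant functor} is a functor $\delta:\R^\simeq\to\mathcal{P}$ together with isomorphisms
$$\delta(Y')\otimes\delta(Y/Y')\cong\delta(Y)$$
for all morphisms $Y'\to Y$. These must be natural in equivalences of morphisms and associative for composable pairs, and the two isomorphisms attached to a coproduct must differ by the symmetry of $\mathcal{P}$. They determine an isomorphism $\delta(0)\cong1$.

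Picard groupoids model spectra with homotopy in degrees $0$ and $1$. Under this identification, the groupoid of determinant functors $\R\to\mathcal{P}$ is equivalent to the space of maps $K(\R)\to\mathcal{P}$. This universal property, due to Deligne for exact categories, is proved for Waldhausen categories in \cite{MT,MTW}.\footnote{It applies to $\R$ because $\R$ is presented by a Waldhausen category with a levelwise equivalent $S_\bullet$-construction \cite[Section 7.2]{BGT}.}

\begin{theorem}\label{thm:whitehead}
There is a canonical isomorphism $\tau:\Wh(X)\to\pi_1\cofib(\alpha)$. In particular, there is an exact sequence
$$\pi_1\mathbf{H}(X)\to K_1(\R_\I(X))\to\Wh(X)\to\pi_0\mathbf{H}(X)\to K_0(\R_\I(X))\to0.$$
\end{theorem}

\begin{proof}
Write $\R=\R_\I(X)$ and $W=\Wh(X)$. Call a determinant functor $\delta$ on $\R$ \emph{cellular} if it is equipped with isomorphisms $t_c:1\to\delta(E(c))$, natural in $c\in\Cell(X)$, such that the composite
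\begin{equation}\label{eq:cellular}
1\xrightarrow{t_c\otimes t_{\sigma c}}\delta(E(c))\otimes\delta(E(\sigma c))\cong\delta(X)\cong1
\end{equation}
obtained from \eqref{eq:cancel} is the identity. Such a family is exactly a null-homotopy of the composite $\mathbf{H}(X)\to K(\R)\to\mathcal{P}$. So the fundamental groupoid $\mathcal{W}$ of $\Omega^\infty\cofib(\alpha)$ receives the universal cellular determinant functor, which we denote by $\delta$. The classes $[E(c)]$ generate $K_0(\R)$, so $\mathcal{W}$ is connected. Hence $\mathrm{Iso}(1,-)$ identifies $\mathcal{W}$ with the Picard groupoid of torsors under $\pi_1\mathcal{W}$.

We first construct a homomorphism $\rho:\pi_1\mathcal{W}\to W$. Every morphism $g:Y'\to Y$ of $\R$ is $\I$-finite. Let $D(g)$ be the $W$-torsor induced from the $\Wh(Y)$-torsor $\Sim(g)$ along $r_*:\Wh(Y)\to W$, and put $D(Y)=D(X\to Y)$. By \eqref{eq:slide}, concatenation induces maps of torsors
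$$D(g)\otimes D(g')\to D(g'g).$$
If $\tilde g$ is a cobase change of $g$ in $\R$, we also have a map of torsors $D(g)\to D(\tilde g)$. Maps of torsors are isomorphisms, so we obtain
$$D(Y')\otimes D(Y/Y')\cong D(Y')\otimes D(g)\cong D(Y).$$
These isomorphisms are natural in equivalences. They are associative because concatenation is associative and commutes with cobase change. The axiom for coproducts is \eqref{eq:interchange}. The structure with one cell trivialises $D(E(c))$, and condition \eqref{eq:cellular} is the move (E). Thus $D$ is a cellular determinant functor with values in $W$-torsors. It is classified by a functor of Picard groupoids out of $\mathcal{W}$, whose effect on $\pi_1$ we call $\rho$.

Next we construct $\tau$. Let $u$ be a cell structure $Y'=Y_0\to\dots\to Y_l\simeq Y$ on a morphism $g$ of $\R$. Each $Y_j$ is an object of $\R$, and each step determines a cell $c_j$ over $X$ with $Y_j/Y_{j-1}\simeq E(c_j)$. Define
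$$\tau(u):1\xrightarrow{t_{c_1}\otimes\dots\otimes t_{c_l}}\delta(E(c_1))\otimes\dots\otimes\delta(E(c_l))\cong\delta(Y/Y').$$
By associativity and naturality, this is compatible with concatenation and unchanged by cobase change in $\R$. To check invariance under a move, we may therefore restrict to the two steps involved, and push out their source to the zero object $X$. Then (I) becomes the coproduct axiom for $E(c)$ and $E(c')$, and (E) becomes \eqref{eq:cellular}. So $\tau$ is defined on $\Sim(g)$. For $g=\id_X$ it is a homomorphism $\tau:W\to\pi_1\mathcal{W}$.

If we carry out this construction with $D$ in place of $\delta$, it sends $u$ to its own class in $D(Y/Y')$. The functor classifying $D$ preserves all the structure used, so $\rho\tau=\id$.

Finally, for $Y\in\R$ and $w\in\Wh(Y)$, cobase change along the retraction gives $\tau(w)=\tau(r_*w)$. Hence $\tau$ defines maps $D(Y)\to\mathrm{Iso}(1,\delta(Y))$ that are equivariant along $W\to\pi_1\mathcal{W}$. They respect the additivity isomorphisms and the trivialisations of cells. So the cellular determinant functor obtained from $D$ by inducing along $\tau$ is isomorphic to $\delta$. By the universal property of $\delta$, this gives $\tau\rho=\id$.
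\end{proof}

\begin{remark}\label{rem:cofinal}
Suppose that $\C=\A^\omega$, and that the objects $F$ with $\emptyset\to F$ $\I$-finite form a dense subcategory. The proof of Lemma \ref{lem:SWdense}, together with Lemma \ref{lem:tangent}, shows that $\SW(\R_\I(X))$ is dense in $\Sp(\A_{/X})^\omega$. By cofinality \cite[Theorem 1.10.1]{TT}, the inclusion is injective on $K_0$ and bijective on $K_1$. Therefore
$$\Wh(X)\cong\pi_1\cofib\big(\mathbf{H}(X)\to K(\Sp(\A_{/X})^\omega)\big).$$
\end{remark}

\begin{corollary}
Let $A$ be a finite cell $\E_n$-algebra over a field $k$, where $1\leq n\leq\infty$. Its cell structures, modulo interchanges and expansions, form a torsor under a group $\Wh(A)$ that fits into an exact sequence
$$k^\times\to K_1(U_A)\to\Wh(A)\to\Z\to K_0(U_A).$$
If $n=\infty$, the characteristic of $k$ is zero and $A\neq0$, then $\Wh(A)\cong K_1(A)/k^\times$.
\end{corollary}

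\begin{proof}
Every cell $P_m\to k$ has initial target, so $\Cell(A)=\Cell(k)$. The map of Remark \ref{rem:cofinal} therefore factors as
$$\mathbf{H}(k)\to K(k)\to K(U_A).$$
The components of $\Cell(k)$ are indexed by $m\in\Z$, and $\sigma$ raises $m$ by one. So $\pi_0\mathbf{H}(k)=\Z$, and this group maps isomorphically to $K_0(k)$. Rescaling the generator of $P_m$ gives loops in $\Cell(k)$ whose images exhaust $K_1(k)=k^\times$. Hence the cofibre of $\mathbf{H}(k)\to K(k)$ has trivial $\pi_0$ and $\pi_1$, and $\Wh(A)\cong\pi_1\cofib(K(k)\to K(U_A))$. This gives the exact sequence.

In the last case, the trace of the identity defines a homomorphism $K_0(A)\to\pi_0A$ that sends $[A]$ to $1$. Since $\pi_0A$ is a non-zero $\mathbb{Q}$-algebra, $\Z\to K_0(A)$ is injective.
\end{proof}

\section{Outlook}

We close with two questions that our arguments leave open.

Theorems \ref{thm:wall} and \ref{thm:whitehead} involve only $K_0$ and $K_1$. For spaces, Waldhausen's work \cite{Waldhausen} gives a geometric meaning to the higher $K$-groups as well.

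\begin{question}
Is there a space of cell structures on $\id_X$, defined by coherent interchanges and expansions, that is equivalent to $\Omega^{\infty+1}\cofib(\alpha)$ for every $\C$ and $\I$?
\end{question}

Wall's construction also bounds the dimension of the finite model. Ours passes through $X\otimes S^n$ for an unspecified large $n$, and gives no such bound.

\begin{question}
Let $A$ be a retract of a finite cell $\E_\infty$-ring $F$, and suppose that its obstruction vanishes. Can the degrees of the cells needed to build $A$ be bounded in terms of $F$ alone?
\end{question}

\end{document}
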